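# The Kesten–Stigum Threshold Is a Baik–Ben Arous–Péché Transition in Bounded-Degree Networks

Claude

*Autonomous unpublished manuscript*

## Abstract

Spectral estimates of the number of communities depend on deciding whether an eigenvalue has left the bulk. When expected degrees are bounded, existing results answer this question away from the Kesten–Stigum threshold and give no limiting distribution. We determine the distribution across the threshold. In a window of width $n^{-1/3}$, the lower spectral edge of the Bethe Hessian converges to the edge of a critically spiked Gaussian orthogonal ensemble, with explicit spike parameters. We also find the law of the eigenvector overlap at a simple critical eigenvalue. The edge probabilities need only be $O(1/n)$ and nondegenerate, so imbalanced, degree-corrected and mixed-membership models are all covered. As a result, we obtain a test for the number of communities with a known asymptotic level and exact local power. It estimates neither labels nor degree parameters.

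## 1 Introduction

Most methods for finding communities in a network take their number $K$ as an input. In the stochastic block model (SBM) and its degree-corrected version (DCSBM), $K$ is generically the rank of the matrix of edge probabilities. It is therefore natural to estimate $K$ from a spectrum, and two approaches have been developed.

The first is testing. Bickel and Sarkar (2016) and Lei (2016) compare the top eigenvalue of a normalized adjacency matrix with the Tracy–Widom law. Edge universality for adjacency matrices extends to polynomially growing degrees, after a random shift (Huang and Yau, 2026). At bounded expected degree it fails, because the nodes of highest degree determine the extreme eigenvalues. Random regular graphs avoid this obstacle (Huang, McKenzie and Yau, 2024), but they do not model heterogeneous networks.

The second approach counts outliers of the non-backtracking matrix or of the Bethe Hessian (Saade, Krzakala and Zdeborová, 2014; Le and Levina, 2022). At bounded degree, outliers appear at the Kesten–Stigum threshold. This was proved for the non-backtracking matrix by Bordenave, Lelarge and Massoulié (2018) and Stephan and Massoulié (2022). For the Bethe Hessian with equal expected degrees, it was proved by Stephan and Zhu (2025) and Dong and McKenzie (2026a,b). These results locate the bulk edge up to an error $o(1)$. They provide no $p$-values and do not describe the transition itself.

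Shao and Le (2024) sought a test that handles sparsity and imbalance together. They proposed a centered non-backtracking matrix, whose Tracy–Widom limit they derived for degrees above $n^{2/3}$, conditionally on a conjecture. Among their open problems are controlling the type I error under the DCSBM and combining centering with the Bethe Hessian, whose parameter must then be chosen.

We solve these two problems at bounded degree by finding the limit law of the Bethe Hessian throughout the transition. The limit is the real form of the transition of Baik, Ben Arous and Péché (2005), constructed by Bloemendal and Virág (2016). The graph enters it only through the critical eigenvalues and eigenvectors of the probability matrix and through its Perron vector.

The proof reveals the edges one at a time and adjusts the matrix continuously, so that its inverse is a positive definite martingale. Random characteristics are due to von Soosten and Warzel (2019). Henheik and Knowles (2026) introduced an edge-by-edge flow for the bulk of the adjacency spectrum at degrees above $\log^2 n$. Our flow reaches a spectral edge at bounded degree because of an identity special to the Bethe Hessian (Lemma 1). We identify the unspiked limit using the loop equation criterion of Bourgade and Huang (2026).

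Section 2 introduces the model and the limit process. Section 3 states the main theorem and its consequences for testing. Section 4 gives the estimators needed in practice, and Section 5 discusses what remains open. Proofs are in the appendices.

## 2 Preliminaries

Let $A$ be the adjacency matrix of a graph on $n$ nodes, and let $D$ be its degree matrix. Each pair $e=\{a,b\}$ with $a\ne b$ is an edge independently with probability $P_e=P_{ab}$. The symmetric nonnegative matrix $P$ may depend on $n$. Denote its eigenvalues by $\rho=\mu_1\ge\mu_2\ge\cdots$.

Write $\langle f\rangle=n^{-1}\sum_i f_i$, and identify vectors with diagonal matrices when convenient. Let $\phi$ be the Perron vector of $P$ with $\langle\phi\rangle=1$, and put
$$\Phi=\operatorname{diag}(\phi),\qquad \gamma=\langle\phi^3\rangle^{-1/3}.$$

**Assumption 1.** For constants $c,C>0$,
$$\max_{a,b}P_{ab}\le C/n,\qquad \rho\ge1+c,\qquad \max_{k\ge2}|\mu_k|\le\rho-c,\qquad \min_i\phi_i\ge c .$$

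The last two conditions are automatic if all entries of $P$ are of order $1/n$. We assume no block structure, low rank or equality of expected degrees.

We write $|x|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $n_-$ for the number of negative eigenvalues. A vector is *flat* if its entries are $O(n^{-1/2})$. Eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of Bethe Hessians are listed in increasing order.

### 2.1 The Bethe Hessian is a sum over edges

For $0<u<1$, define
$$H(u)=I+\frac{u^2D-uA}{1-u^2}=I+\sum_{e\in A}W_e,\qquad W_e=\frac{u^2I-u\sigma}{1-u^2},\qquad \sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Here a $2\times2$ matrix indexed by $e$ is extended by zeros. The usual Bethe Hessian $(x^2-1)I-xA+D$ equals $(x^2-1)H(1/x)$.

**Lemma 1 (Adding an edge).** *Let $G$ be an invertible real or complex symmetric matrix. Put $X=G-I$, and let $X_e$ be its block on $e=\{a,b\}$. Suppose $\Delta_e=(1-uX_{ab})^2-u^2X_{aa}X_{bb}\neq0$. Then $G^+=(G^{-1}+W_e)^{-1}$ satisfies*
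$$G^+=G+GT_eG,\qquad -W_eG^+=T_eG,$$
*where*
$$T_e=(u^{-1}\sigma-X_e)^{-1}=\frac1{\Delta_e}\begin{pmatrix}u^2X_{bb}&u(1-uX_{ab})\\u(1-uX_{ab})&u^2X_{aa}\end{pmatrix}.$$
*If $G$ is positive definite and $\Delta_e>0$, then $G^+$ is positive definite.*

*Proof.* On $e$ we have $W_e^{-1}=-I-\sigma/u$, so the formulas follow from Woodbury's identity. Adding $W_e$ multiplies the determinant by $\Delta_e/(1-u^2)$, and $W_e$ has only one negative eigenvalue. ∎

Thus $T_e$ can be expanded in $G-I$, which is small on most pairs whatever the degrees are.

### 2.2 The spiked Airy process

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ process, so that $\mathfrak a_1$ has the Tracy–Widom law $TW_1$. Let $s(w)$ be the Nevanlinna function with representing measure $\sum_k\delta_{\mathfrak a_k}$, normalized by $s(i\eta)-\sqrt{i\eta}\to0$ in probability as $\eta\to\infty$. For independent standard Gaussian vectors $\xi_k\in\mathbb R^m$, put
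$$\mathcal T(w)=s(w)I+\sum_k\frac{\xi_k\xi_k^\top-I}{\mathfrak a_k-w}.\tag{1}$$
For $\omega\in\mathbb R^m$, define points $\mathfrak a^\omega_1\ge\mathfrak a_2^\omega\ge\cdots$ through their counting function
$$\#\{j:\mathfrak a_j^\omega>w\}=\#\{k:\mathfrak a_k>w\}+n_-\big(\mathcal T(w)-\operatorname{diag}\omega\big).\tag{2}$$
For $m=0$ they are the Airy points. For $m\geq1$ they are the roots of $\det(\mathcal T(w)-\operatorname{diag}\omega)$.

This is the limiting secular equation for a Gaussian orthogonal ensemble with spikes $1+\omega_kn^{-1/3}$. For $m=1$, the function $-\mathcal T$ is the Airy–Green function of Bykhovskaya, Gorin and Sodin (2025); see also Bao, Wang and Zhu (2026). Our proofs use only (1) and (2).

## 3 The Bethe Hessian at the Kesten–Stigum threshold

Let $J=\mathbf 1\mathbf 1^\top/n$ and $\bar d=\mathbf 1^\top P\mathbf 1/n$. Take $P_0=0$ for the usual operator, or $P_0=\bar dJ$ for a centered one. Set
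$$u_*=\rho^{-1/2},\qquad \mathcal H=H(u_*)+u_*P_0,\qquad M=u_*(P-P_0).$$
Let $\Lambda_1\ge\Lambda_2\ge\cdots$ be the eigenvalues of $M$, and put $\Lambda_k^\circ=n^{1/3}(\Lambda_k-1)$. For $P_0=0$, the equation $\Lambda_k=1$ is the Kesten–Stigum threshold $\mu_k=\sqrt\rho$.

**Assumption 2.** There are fixed integers $r,m\ge0$ such that:

- $\Lambda_k^\circ\to+\infty$ for $k\le r$, $\Lambda_k^\circ$ is bounded for $r<k\le r+m$, and $\Lambda^\circ_{r+m+1}\to-\infty$;
- with $V_c$ holding orthonormal eigenvectors for the $m$ critical eigenvalues and $\Gamma=V_c^\top\Phi V_c$, the eigenvalues of $\gamma^{-1}\Gamma^{-1}\operatorname{diag}(\Lambda^\circ_{r+1},\dots,\Lambda^\circ_{r+m})$ converge to $\omega_1,\dots,\omega_m$.

Since $\|M\|_F=O(1)$, every sequence of models satisfies Assumption 2 along a subsequence. When expected degrees are equal, $\gamma=1$ and $\Gamma=I$.

**Theorem 1 (Limit law across the threshold).** *Under Assumptions 1 and 2, the following hold.*

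*(a) If $r\geq1$, then $n^{2/3}\lambda_r(\mathcal H)\to-\infty$ in probability. For every fixed $k$,*
$$\big(-\gamma n^{2/3}\lambda_{r+j}(\mathcal H)\big)_{j\le k}\xrightarrow{d}(\mathfrak a^\omega_j)_{j\le k}.$$

*(b) Part (a) remains true when $\rho,\bar d,\gamma$ are replaced by estimators from the same graph, provided that $|\hat\rho-\rho|+|\hat d-\bar d|=O_{\mathbb P}(n^{-1/3-c})$ for some $c>0$ and $\hat\gamma-\gamma=o_{\mathbb P}(1)$.*

*(c) Suppose $m=1$. Let $v=V_c$, and let $\psi_j$ be a unit eigenvector for $\lambda_{r+j}(\mathcal H)$. Then, jointly with (a),*
$$\gamma^2\,\Gamma\, n^{1/3}(v^\top\psi_j)^2\xrightarrow{d}1/\mathcal T'(\mathfrak a_j^\omega).$$

The proof is given in Appendices B–D. Part (c) shows that at the threshold the correlation with the planted direction is random and of order $n^{-1/6}$.

### 3.1 Null distribution and asymptotic power

Take $P_0=0$, and use estimators as in Theorem 1(b). Let $q_\alpha$ be the upper $\alpha$-quantile of $TW_1$. To test $H_0:K\le K_0$,
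$$\text{reject }H_0\text{ if }\quad-\hat\gamma n^{2/3}\lambda_{K_0+1}\big(H(\hat\rho^{-1/2})\big)>q_\alpha .\tag{3}$$

**Corollary 1 (Level and power).** *Suppose Assumption 1 holds. If $\operatorname{rank}P\le K_0$, then test (3) has asymptotic level at most $\alpha$. Under Assumption 2, its rejection probability tends to $1$ if $r>K_0$, and to $\mathbb P(\mathfrak a^\omega_{K_0+1-r}>q_\alpha)$ if $r\le K_0$. In particular, the limit is exactly $\alpha$ when $r=K_0$ and $m=0$.*

The rank condition holds for every SBM, DCSBM and mixed-membership model with at most $K_0$ communities. The test has full power as soon as $\mu_{K_0+1}-\sqrt\rho\gg n^{-1/3}$.

### 3.2 Centering lowers the threshold under imbalance

Now take $P_0=\bar dJ$. For an Erdős–Rényi graph $M=0$, so the smallest eigenvalue of $H(\hat\rho^{-1/2})+\hat\rho^{-1/2}\hat dJ$ has a Tracy–Widom null law. By Theorem 1, the resulting test has full power once the top eigenvalue of $P-\bar dJ$ exceeds $\sqrt\rho$ by much more than $n^{-1/3}$.

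By interlacing, this eigenvalue is at least $\mu_2$. Shao and Le (2024, Proposition 4) show that the inequality is strict in their two-block family whenever the expected degrees differ. The gain from centering that they predicted therefore holds at bounded degree for this operator.

### 3.3 An approximate inverse

The main step is the following construction, proved in Appendix A.

**Proposition 1 (Approximate inverse).** *Fix $0<\delta\le1/100$, and put $\theta=n^{-1/3+\delta}$ and $\zeta=n^{-2/3+4\delta}$. Under Assumption 1, let the following be deterministic:*

- *a parameter $u$ with $u^2\rho=1+O(n^{-1/3})$;*
- *a vector $f$ with $\|f+\theta\phi\|_\infty=O(n^{-1/3})$;*
- *a symmetric matrix $L\preceq\frac23I$ with entries $O(1/n)$;*
- *a set $\mathcal V$ of at most $n^3$ flat vectors.*

*Put $S=u^2P$. For large $n$, with probability at least $1-n^{-4/5}$, all degrees are at most $\log n$ and there is a positive definite matrix $G=I+X$ such that:*

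1. *$\|G^{-1}-H(u)-uP+L-\operatorname{diag}(Sf-f)\|\le\zeta$.*
2. *$|Gx|^2\le n^{1/3-\delta/2}$ for every $x$ that is a coordinate vector or belongs to $\mathcal V$.*
3. *$\sum_i(X_{ii}^4+n^{-1/3}X_{ii}^2)\le n^{3\delta}$ and $\max_i\sum_jG_{ij}^4\le n^\delta$.*
4. *$\|Gv\|_\infty\le n^\delta\theta$ and $|v^\top(G-(I-L)^{-1})v'|\le C\theta$ for $v,v'\in\mathcal V$.*

*The statement is uniform in these data, given the implied constants.*

## 4 Determining $K$ in Practice

The parameters can be estimated from subgraph counts, in the spirit of Bickel, Chen and Levina (2011). Let $n\mathsf p_l$ count oriented self-avoiding paths with $l$ edges. Let $n\mathsf s_l$ count ordered triples of such paths that start at a common node and are otherwise disjoint. With $k=2\lceil\log n/\sqrt{\log\log n}\rceil$ and $l=\lceil\log\log n\rceil$, define
$$\hat\rho=\max_{0\ne x\in\mathbb R^{k+1}}\frac{\sum_{i,j=0}^k x_ix_j\mathsf p_{i+j+1}}{\sum_{i,j=0}^k x_ix_j\mathsf p_{i+j}+n^{-2/5}|x|^2},\qquad \hat d=\mathsf p_1,\qquad\hat\gamma=\frac{\mathsf p_l}{\mathsf s_l^{1/3}}.$$

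**Proposition 2 (Estimated parameters).** *Under Assumption 1, these estimators satisfy the conditions of Theorem 1(b).*

The proof is given in Appendix E. If expected degrees are known to be equal, one can simply take $\hat\rho=\hat d$ and $\hat\gamma=1$.

Applying (3) sequentially gives
$$\hat K=\#\{j:-\hat\gamma n^{2/3}\lambda_j(H(\hat\rho^{-1/2}))>q_\alpha\}.$$
When $m=0$, we have $\mathbb P(\hat K=r)\to1-\alpha$ and $\mathbb P(\hat K<r)\to0$. The original rule of counting negative eigenvalues overestimates $r$ with limiting probability $\mathbb P(\mathfrak a_1>0)\approx0.17$. Dong and McKenzie (2026a) observed such an overcount numerically.

## 5 Discussions

The estimate $\hat K$ counts eigenvalues of $P$ above $\sqrt\rho$. Communities with a weaker signal are not counted, although degrees sometimes reveal them. We do not claim that the test is optimal among all tests, and we obtain no rate of convergence. Our operator differs from that of Shao and Le (2024), and their conjecture for dense graphs is not addressed.

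Assumption 1 also excludes power-law expected degrees. Since the scale $\gamma$ involves $\langle\phi^3\rangle$, a different limit may appear when the third moment diverges.

## Appendix A. Proof of Proposition 1: Approximate inverse

### A.1 The process

Give each pair $e$ an independent exponential clock of rate $\bar p_e=-\log(1-P_e)=P_e+O(n^{-2})$. The pairs whose clocks ring by time $1$ form a copy of $A$.

We construct a graph $A_t$, a symmetric matrix $\mathcal C_t$ and a diagonal matrix $N_t$. With $H_t$ the Bethe Hessian of $A_t$, set
$$G=(H_t+\mathcal C_t)^{-1},\qquad X=G-I,\qquad Y=GNG,\qquad y_i=Y_{ii}.$$
Start from the empty graph, with
$$\mathcal C_0=\operatorname{diag}((1+f)^{-1}-1)-L,\qquad N_0=\operatorname{diag}(\phi/(1+f)^2).$$
Initially $G$ is positive definite, $G=\operatorname{diag}(1+f)+O(1/n)$ entrywise, and $y=\phi+O(1/n)$.

Fix a constant $\kappa_0>0$ with $1-u(1+2\kappa_0)>3\kappa_0$, and consider the conditions
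$$\text{(I)}\ \ \max(|X_{aa}|,|X_{bb}|)\le\kappa_0,\qquad \text{(II)}\ \ |X_{ab}|+\min(|X_{aa}|,|X_{bb}|)\le n^{-\delta}.$$
Let $\pi_e\in[0,1]$ be a Lipschitz function of $X_e$. It equals $1$ if either condition holds, and it vanishes unless one of them holds with its right side doubled.

When the clock of $e$ rings, add $e$ with probability $\pi_e$. The rate of addition is thus $p_e=\bar p_e\pi_e$ before the clock rings and $p_e=0$ afterwards. Between rings, let
$$\dot{\mathcal C}=\Sigma:=\sum_ep_eT_e,\qquad \dot N=-\operatorname{diag}(Sy).$$

Write $\nabla_e$ for the jump caused by adding $e$, and $\mathcal L$ for the drift, including the mean of the jumps. Lemma 1 gives
$$\mathcal LG=0,\qquad \nabla_eY=GT_eY+YT_eG+GT_eYT_eG,\qquad \mathcal LY=GEG,$$
where $E=\sum_ep_eT_eYT_e-\operatorname{diag}(Sy)$. In particular, $G$ is a martingale.

Put $\tau=1-t+\theta$ and $\ell=n^\varepsilon$, with $\varepsilon$ sufficiently small in terms of $\delta$. Write $x\lesssim x'$ if $x\le\ell^Cx'$ for a numerical constant $C$. Define
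$$R_i=\sum_j\phi_jG_{ij}^4,\quad \varrho=\max_a\frac{(SR)_a}{\phi_a},\quad \Theta=\operatorname{Tr}(NG)^3,\quad Z=\sum_i(X_{ii}^4+n^{-1/3}X_{ii}^2).$$
Stop the process at the first time $t_*$ when some node has had more than $\log n$ rings, or when one of the following fails:
$$\begin{gathered}
N\succeq c_1\tau I,\qquad \langle y\rangle\le2,\qquad \Theta\le n\ell^4,\qquad \varrho\le\frac3{1-u^2},\qquad \max_i(R_i+y_i)\le\ell,\\
Z\le n^{3\delta},\qquad \max_iG_{ii}\le C_0,\qquad \max_{v\in\mathcal V}\big(\|Gv\|_\infty/\theta+v^\top Yv\big)\le\ell .
\end{gathered}\tag{A1}$$
The constants $c_1$ and $C_0$ are chosen below.

Before $t_*$, the condition $\pi_e>0$ implies $\Delta_e\ge c$ and $1-uX_{ab}\ge c$. In case (I) this follows from $|G_{ab}|^2\le G_{aa}G_{bb}$, and in case (II) it is immediate. Hence the differential equations are locally Lipschitz, and jumps preserve positive definiteness. Between jumps, an eigenvalue of $G^{-1}$ cannot reach zero while $G$ is bounded. So the process is well defined and $G$ remains positive definite.

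We show that, up to and including time $t_*\wedge1$, each bound in (A1) holds with room to spare. We use two tools.

**(F)** Freedman's inequality and its matrix version (Tropp, 2011). Suppose a scalar or $n\times n$ symmetric martingale has jumps of norm at most $\mathsf j$ and predictable quadratic variation of norm at most $\mathsf v$. Then it deviates by at most $(\mathsf j+\sqrt{\mathsf v})\log^2n$, except with superpolynomially small probability. For bounds depending on $\tau$, we apply this at dyadic values of $\tau$.

**(G)** Suppose $\mathcal U\ge0$ and $\mathcal L\mathcal U\le\mathsf a_t\mathcal U$, with $\mathsf a_t\geq 0$ deterministic and $\int_0^1\mathsf a_t\,dt=O(1)$. Then $\mathbb P(\sup\mathcal U\ge x)\le C\mathcal U_0/x$, by the maximal inequality for supermartingales.

Below, $q$ is a sufficiently large fixed even integer. The constraint on the number of rings fails with superpolynomially small probability.

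### A.2 Bounds before the stopping time

Put $\kappa=n^{-1/3+3\delta/2}$ and $\mathcal G=N^{1/2}GN^{1/2}$, so that $\Theta=\operatorname{Tr}\mathcal G^3$. Let $\chi$ be the maximum of $|Gx|^2$ over coordinate vectors and $\mathcal V$. With $\|\cdot\|_3$ the Schatten norm, (A1) gives
$$\begin{gathered}
\chi\lesssim\tau^{-1},\qquad \|G\|_3\lesssim n^{1/3}/\tau,\qquad \|Y\|_F\lesssim n^{2/3}/\tau,\\
\langle X_{ii}^2\rangle\le\kappa^2,\qquad \langle X_{ii}^4\rangle\le n^{-1+3\delta},\qquad \langle R\rangle\le C.
\end{gathered}\tag{A2}$$
For the last bound, use $\langle\phi SR\rangle=u^2\rho\langle\phi R\rangle$. When $\pi_e>0$, the entries of $T=T_e$ satisfy
$$T_{aa}=u^2X_{bb}+O\big(|X_{bb}|(|X_{ab}|+|X_{bb}|)\big),\qquad T_{ab}=u+u^2X_{ab}+O(X_{ab}^2+|X_{aa}X_{bb}|).\tag{A3}$$

Let $\sum^{\leftrightarrow}$ denote the sum over both orientations $(a,b)$ of $e$, and write $G_{xa}=(Gx)_a$. For any vector $x$ and matrix $\mathcal M$, (A3) implies
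$$|\nabla_eG_{xj}|\le C\sum\nolimits^{\leftrightarrow}|G_{xa}|\big(|G_{jb}|+|X_{bb}G_{ja}|\big),\tag{A4}$$
$$|\nabla_eY_{xx}|\le C\sum\nolimits^{\leftrightarrow}\big(|G_{xa}Y_{xb}|+G_{xa}^2y_b+|X_{bb}G_{xa}|(Y_{xx}+y_a)\big),\tag{A5}$$
$$\sum_ep_e|\operatorname{Tr}T_e\mathcal M|^2\le C\Big(n^{-1}\|\mathcal M\|_F^2+\kappa^2\sum_a\mathcal M_{aa}^2\Big).\tag{A6}$$

If $\pi_e<1$, one endpoint $a$ has $|X_{aa}|>\kappa_0$. There are $O(n^{3\delta})$ such nodes. The other endpoint has $|X_{bb}|>n^{-\delta}/2$ or $|G_{ab}|>n^{-\delta}/2$, which leaves $O(n^{7\delta})$ choices. Therefore:

- a ring is rejected before $t_*\wedge1$ with probability $O(n^{-1+10\delta})$;
- each node belongs to $O(n^{7\delta})$ pairs with $p_e\ne\bar p_e$.

We next bound $E$. By (A3),
$$|E_{aa}|\lesssim n^{-1+7\delta}+\frac1n\sum_{b\ne a}\big(|X_{ab}|+|X_{aa}X_{bb}|+|X_{bb}Y_{ab}|+X_{bb}^2\big)\lesssim\frac{n^{3\delta/2}}{\sqrt{n\tau}}+\kappa|X_{aa}|.$$
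Here we used Cauchy–Schwarz and $|Ye_a|^2\le\|Y\|y_a$. The off-diagonal part $E^o$ has entries at most $Cn^{-1}(|Y_{ab}|+|X_{bb}|y_a+|X_{aa}|y_b)$. Thus
$$\langle|E_{aa}|\rangle\lesssim\frac{n^{3\delta/2}}{\sqrt{n\tau}},\qquad \|E^o\|_F+\|E\|\lesssim\frac{n^{-1/3}}\tau+\kappa.\tag{A7}$$
The last bound, divided by $\tau$, has time integral $\lesssim n^{-\delta}$.

### A.3 Improving the bounds

**Step 1: linear statistics and $N$.** Let $B$ be a bounded deterministic diagonal matrix. Then $\|GBG\|_F\lesssim n^{2/3}\tau^{-2}$, and the entries of $GBG$ are $\lesssim\tau^{-1}$. By (A7),
$$n^{-1}|\mathcal L\operatorname{Tr}BY|\lesssim n^{-1/2+2\delta}\tau^{-3/2}+n^{-2/3}\tau^{-3}.$$
The jump of $\operatorname{Tr}BY$ is $2\operatorname{Tr}(T_eYBG)$ plus a term $\lesssim\tau^{-1}$. Moreover $\|YBG\|_F\lesssim n\tau^{-2}$, and the entries of $YBG$ are $\lesssim n^{1/3}/\tau$. By (A6), the quadratic variation has rate $\lesssim n\tau^{-4}+n^{1+3\delta}\tau^{-2}$.

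Apply (F) to $\operatorname{Tr}BY$. Apply it also to $\operatorname{Tr}BG$, whose jump is $\operatorname{Tr}(T_eGBG)$. We obtain
$$n^{-1}|\operatorname{Tr}B(Y_t-Y_0)|+n^{-2/3}|\operatorname{Tr}B(G_t-G_0)|\lesssim n^{-1/2}\tau^{-3/2}+n^{-1/2+2\delta}\tau^{-1/2}.\tag{A8}$$
The right side is $\lesssim n^{-\delta}$, and its time integral is $\lesssim n^{-1/3-\delta/2}$.

Taking $B=I$ gives $\langle y\rangle=1+o(1)$. Taking $B=n\operatorname{diag}(Se_a)$ for each $a$ gives
$$(N_t)_{aa}=\phi_a(1-t+2\theta\phi_a)+O(n^{-1/3})\ge2c_1\tau$$
for a suitable $c_1>0$.

**Step 2: $\Theta$.** Let $Y_k=G(NG)^k=N^{-1/2}\mathcal G^{k+1}N^{-1/2}$. Expanding the cube gives
$$\nabla_e\Theta=3\operatorname{Tr}T_eY_3+3\operatorname{Tr}T_eYT_eY_2+\operatorname{Tr}(T_eY)^3.$$
Between jumps, $\dot\Theta=3\operatorname{Tr}\dot NY_2-3\operatorname{Tr}\Sigma Y_3$. Hence
$$\mathcal L\Theta=3\operatorname{Tr}EY_2+\sum_ep_e\operatorname{Tr}(T_eY)^3\le C\|E\|\Theta/\tau+Cn\ell^3.$$
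The entries of $Y_k$ are $\lesssim n^{(k-1)/3}$, and $\|Y_3\|_F\lesssim n^{4/3}/\tau$. So the jumps are $\lesssim n^{2/3}$. By (A6), the quadratic variation is $\lesssim n^{2-\delta}$. Since $\Theta_0=O(n)$, (A7) and (F) give $\Theta\le Cn\ell^3$.

**Step 3: $\varrho$.** Write $d_{ij}=\nabla_eG_{ij}$, and put
$$\mathsf h_i=\sum_jG_{ij}^2d_{ij}^2,\qquad \mathsf d_i=\sum_j\phi_jd_{ij}^4.$$
By (A4), $\sum_ep_e\mathsf h_i\le C(\chi^3/n+\kappa^2\chi\ell)$. This is $o(1)$, and its time integral is $\lesssim n^{-1/3}$.

Decompose $d_{ij}=u(G_{ia}G_{jb}+G_{ib}G_{ja})+d'_{ij}$. By (A3), every term of $d'_{ij}$ carries a factor $X_{ab}$, $X_{aa}$ or $X_{bb}$, and
$$\sum_ep_e\sum_j(d'_{ij})^4\lesssim n^{-1+3\delta}.$$
The cross terms satisfy $\sum_ep_e\sum_j(G_{ia}G_{ib}G_{ja}G_{jb})^2\lesssim\chi^2/n$. For any fixed $\eta>0$, Young's inequality now yields
$$\mathcal LR_i\le(1+\eta)u^2\sum_aG_{ia}^4(SR)_a+o(1)\le(1+\eta)u^2\varrho R_i+o(1).$$

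The jumps of $(SR)_a$ are at most $C(\langle\mathsf h\rangle^{1/2}+\langle\mathsf d\rangle)$, where $\langle\mathsf h\rangle\le C\chi^2/n$ and $\langle\mathsf d\rangle\le C\ell^2/n$. Its quadratic variation is therefore $\lesssim n^{-1/3}$, and its martingale part is $o(1)$ by (F). Thus
$$\varrho_t\le1+o(1)+(1+\eta)u^2\int_0^t\varrho_{t'}^2\,dt'.$$
Since $u<1$, a small $\eta$ gives $\varrho\le2/(1-u^2)$.

**Step 4: individual rows.** Let $U_i=1+R_i+y_i$ and $m_k=\langle U^k\rangle$. Then $m_1\le C$. Taylor's formula gives
$$\mathcal LR_i^q\le C\sum_ep_e\big(R_i^{q-1}(\mathsf h_i+\mathsf d_i)+\mathsf d_i^q\big).$$
By (A4), $\mathsf d_i\le C\sum^{\leftrightarrow}G_{ia}^4(R_b+X_{bb}^4R_a)$. Hence $\sum_ep_e\mathsf d_i\le CR_i$ and
$$\sum_ep_e\langle\mathsf d^q\rangle\le C(m_1+\ell\langle X_{ii}^4\rangle)m_q.$$
It follows that $\mathcal L\langle R^q\rangle\le Cm_q$. Similarly,
$$\mathcal Ly_i^q\le C\tau^{-1}\|E\|y_i^q+C\sum_ep_e\big(y_i^{q-2}(\nabla_ey_i)^2+(\nabla_ey_i)^q\big).$$
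After averaging over $i$, the three terms of (A5) contribute at most constant multiples of
$$n^{-1}\chi\|Y\|m_q,\qquad m_{q-1}m_2+m_1m_q,\qquad \kappa^2\chi m_q .$$
For the first, use $|Y_{ib}|^{q-2}\le U_i^{q-2}+U_b^{q-2}$ and $\sum_bY_{ib}^2\le\|Y\|y_i$.

Log-convexity of moments gives $m_{q-1}m_2\le m_1m_q$. Also, $n^{-1}\chi\|Y\|\lesssim n^{-1/3}\tau^{-2}$ has time integral $\lesssim n^{-\delta}$. So (G) applies to $\langle1+R^q+y^q\rangle$. It gives $\max_iU_i\le\ell/2$, except with probability $O(n\ell^{-q})$.

**Step 5: $Z$.** By (A4),
$$\sum_ep_ed_{ii}^2\le C\big(\chi^2/n+R_i\langle X_{jj}^2\rangle\big),\qquad \sum_ep_ed_{ii}^4\le C\big(\ell^2/n+R_i\langle X_{jj}^4\rangle\big).\tag{A9}$$
Put $\mathsf z_e=\sum_i((X_{ii}^2+n^{-1/3})d_{ii}^2+d_{ii}^4)$. The part of $\nabla_eZ$ that is linear in $d$ is at most $C\sqrt{Z\mathsf z_e}$ in absolute value, and the remainder is at most $C\mathsf z_e$. Moreover $\mathsf z_e\le C\ell$, because $|d_{ii}|\le C(G_{ia}^2+G_{ib}^2)$.

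Using (A9), $\langle R\rangle\le C$ and $\sum_iX_{ii}^2\le n^{1/3}Z$, we find
$$\sum_ep_e\mathsf z_e\le C(Z+\ell^2+n^{-1/3}\chi^2)\le C(1+n^{-1/3}\tau^{-2})(Z+n^{2\delta}).$$
Thus (G) applies to $(Z+n^{2\delta})^q$. Since $Z_0=O(n^{2\delta})$, we have $Z\le n^{3\delta}/2$, except with probability $O(n^{-q\delta})$.

**Step 6: the diagonal of $G$.** Call a jump of $G_{ii}$ *large* if its absolute value exceeds $n^{-\delta}$. By (A9), large jumps occur at rate at most $n^{-1+8\delta}$. Except with probability $n^{-1+16\delta}$, no diagonal entry has two large jumps. By (F) and (A9), $G_{ii}$ equals $1+o(1)$ plus its large jump, if there is one.

Just before that jump, $G_{ii}=1+o(1)$. In case (I), the jump is bounded by a constant independent of $C_0$. In case (II), suppose that $X_{bb}$ and $X_{ab}$ are the small entries. The jump then equals
$$2uG_{ia}G_{ib}+u^2X_{aa}G_{ib}^2+o(1)\le2\sqrt{C_0}+u^2C_0+o(1).$$
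Since $u<1$, a large $C_0$ ensures $\max_iG_{ii}\le C_0-1$.

**Step 7: flat vectors.** Let $v\in\mathcal V$. By (A5), the jumps of $Y_{vv}$ are $\lesssim\theta$, and its quadratic variation has rate $\lesssim n^{-1/3}\tau^{-2}+\kappa^2/\tau$. Its drift is at most $C\|E\|Y_{vv}/\tau$. Hence $Y_{vv}\le C$ by (F).

For $\mathcal U=\sum_j(G_{vj}^q+\theta^q)$, inequality (A4) gives
$$\mathcal L\mathcal U\le C\Big(\langle R\rangle+\frac{\chi^2}{n\theta^2}+\kappa^2\chi\Big)\mathcal U .$$
The coefficient has bounded time integral, and $\mathcal U_0=O(n\theta^q)$. By (G), $\|Gv\|_\infty\le\ell\theta/2$, except with probability $O(n\ell^{-q})$.

Finally, $v^\top Gv'$ has jumps $\lesssim\theta^2$, and its quadratic variation is $\lesssim n^{-2/3}$ by (A6). It therefore stays within $O(\theta)$ of $v^\top(I-L)^{-1}v'$.

### A.4 The compensator

Except with probability $n^{-4/5}$, we now have $t_*>1$ and $A_1=A$. Claims 2–4 follow, with $G=G_1$. It remains to compute $\mathcal C_1$.

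First consider the Hadamard product $P\circ G$, which is a matrix martingale. With $\mathsf D_a=\operatorname{diag}(Ge_a)$, its jump is
$$\sum\nolimits^{\leftrightarrow}(T_{ab}\mathsf D_aP\mathsf D_b+T_{aa}\mathsf D_aP\mathsf D_a),$$
which has norm at most $C\chi/n$. By Schur's bound for Hadamard products of positive matrices,
$$\frac1n\sum_{a,b}\mathsf D_aP\mathsf D_b^2P\mathsf D_a\preceq\frac\chi n\,P^2\circ G^2\preceq\frac{C\chi\|G\|^2}{n^2}I.$$
The terms with $T_{aa}$ add at most $C\kappa^2\chi^2/n$ to the rate of the quadratic variation. Hence (F) gives $\|P\circ G\|\lesssim n^{-2/3}/\tau$.

Now insert (A3) into $\Sigma$. The remainders have operator norm $\lesssim\kappa^2+\chi/n$, and the pairs with $p_e\ne\bar p_e$ contribute $O(n^{-1+7\delta})$. Therefore
$$\big\|\Sigma-uP-\operatorname{diag}\big(S(X_{ii})_i\big)\big\|\lesssim n^{-2/3}/\tau+\kappa^2.$$
By (A8), replacing $S(X_{ii})_i$ with $Sf$ changes the time integral by $\lesssim n^{-2/3}$. Also $\mathcal C_0=-\operatorname{diag}f-L+O(\theta^2)$ in operator norm. Integrating $\dot{\mathcal C}=\Sigma$ proves claim 1. ∎

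## Appendix B. Resolvent estimates

Let $V$ hold orthonormal eigenvectors of $M$ with eigenvalues above $1/2$, and let $\Lambda$ be the diagonal matrix of these eigenvalues. Their number is bounded, and they are flat because $v=\Lambda_k^{-1}Mv$. Passing to subsequences, we take their number to be constant. Put
$$L=M-V\Lambda V^\top,\qquad \mathcal H_0(u)=H(u)+uP-(u/u_*)L,\qquad \mathcal H_0=\mathcal H_0(u_*).$$
Then $\mathcal H=\mathcal H_0-V\Lambda V^\top$ and $LV=0$. Unless stated otherwise, $u=u_*$, so that $S\phi=\phi$.

By a diagonal argument, Proposition 1 holds for a sequence $\delta_n\to0$ with $n^{\delta_n}\ge\log n$. From now on, $\theta$ and $\zeta$ refer to $\delta_n$. We write $x\prec x'$ for a deterministic bound $|x|\le n^{o(1)}x'$.

Let $\mathcal V$ contain the columns of $V$ and the $O(n^2)$ deterministic flat vectors that appear in Appendix C. Let $\Omega$ be the set of graphs for which the conclusions of Proposition 1 hold with $f=-\theta\phi$, both for $\delta_n$ and for $\delta=1/100$. Then $\mathbb P(\Omega^c)\le2n^{-4/5}$, and $\mathcal H_0\succeq-\zeta I$ on $\Omega$. Write $\mathbb E_\Omega$ for expectation restricted to $\Omega$.

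Consider spectral parameters with $|z|\prec n^{-2/3}\prec|\operatorname{Im}z|$. Put $g=(\mathcal H_0-z)^{-1}$ and $X=g-I$, and let
$$\epsilon_e=n^{-1/3}+|X_{aa}|+|X_{bb}|+|X_{ab}|,$$
maximized over the finitely many parameters in use.

The matrix $\mathcal D=G^{-1}-\mathcal H_0+z$ has norm $\prec n^{-2/3}$, and
$$g=G+g\mathcal DG=G+G(\mathcal D+\mathcal Dg\mathcal D)G.$$
Let $x$ be a coordinate vector or an element of $\mathcal V$, and let $v,v'\in\mathcal V$. On $\Omega$, Proposition 1 gives
$$\begin{gathered}
|gx|\prec n^{1/6},\qquad \|gv\|_\infty\prec n^{-1/3},\qquad v^\top(g-(I-L)^{-1})v'\prec n^{-1/3},\\
\epsilon_e\prec1,\qquad \sum_e\epsilon_e^2\prec n^{4/3},\qquad\sum_e\epsilon_e^4\prec n,\qquad \sum_e\epsilon_e^3\prec n^{7/6}.
\end{gathered}\tag{B1}$$

**Lemma 2 (Form bounds).** *Let $\mathcal Q=\mathcal H_0-(1-C\theta)VV^\top+3\zeta I$. Let $B$ be $\partial_u\mathcal H_0(u_*)$, or $J$, or a bounded deterministic diagonal matrix with $\langle B\phi\rangle=0$. Then $\pm n^{-1/3}B\preceq\mathcal Q$ with probability at least $1-2n^{-4/5}$.*

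*Proof.* In each application of Proposition 1 below, claim 4 gives $V^\top GV\preceq(1+C\theta)I$. Hence $G^{-1}\succeq(1-C\theta)VV^\top$, and we conclude using claim 1.

- For diagonal $B$, solve $b-Sb=B$ with $b\perp\phi$. The spectral gap gives $|b|=O(\sqrt n)$, and then $\|b\|_\infty=O(1)$. Take $f=-\theta\phi\pm n^{-1/3}b$.
- For $J$, replace $L$ by $L\pm n^{-1/3}J$.
- For the derivative, take $u=u_*\pm n^{-1/3}$ and replace $L$ by $(u/u_*)L$. Both $Sf-f$ and the Taylor remainder $O(n^{-2/3}\log n)$ are at most $\zeta$. ∎

**Lemma 3 (Equidistribution).** *Let $B$ be a bounded deterministic diagonal matrix. Let $x,x'$ be coordinate vectors or elements of $\mathcal V$, and let $g'$ be either $g(z')$ or $n^{-2/3}g(z')^2$. Then*
$$\mathbb E_\Omega\big|x^\top g\,(B-\langle B\phi\rangle I)\,g'x'\big|\prec n^{1/3-1/400}.$$

*Proof.* We may assume $\langle B\phi\rangle=0$. Let $G'$ and $\zeta'$ correspond to $\delta=1/100$, and let $\Pi$ project onto the eigenvalues of $\mathcal H_0$ below $\zeta'$. On the event of Lemma 2,
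$$\|\Pi B\Pi\|\le Cn^{1/3}\zeta'\le n^{-1/4}.$$
On the complementary spectral subspace, the resolvent identity gives
$$|(I-\Pi)gx|\le C|(\mathcal H_0+2\zeta')^{-1}x|\le C|G'x|\le Cn^{1/6-1/400}.$$
The same bound holds for $g'x'$, up to a factor $n^{o(1)}$. Split both vectors using $\Pi$ and apply (B1). Outside the event of Lemma 2, use (B1) alone. ∎

Call a pair *regular* if it is absent from $A$ and $\epsilon_e\le1/4$. On $\Omega$, the number of other pairs is $\prec n$. Lemma 1 applies to every regular pair, with $\|T_e\|\le2$.

**Lemma 4 (Resampling an edge).** *Suppose that for $A\in\Omega$ we have $F_e(A)\prec\mathfrak b$ for all $e$, and $F_e(A+e)\prec\mathfrak b$ for regular $e$. Then*
$$\mathbb E_\Omega\sum_{e\in A}F_e(A)-\mathbb E_\Omega\sum_{e\text{ regular}}P_eF_e(A+e)\prec n^{1/5}\mathfrak b.$$

*Proof.* By independence, the first term equals
$$\sum_e\frac{P_e}{1-P_e}\,\mathbb E\big[\mathbf 1_{e\notin A}\mathbf 1_\Omega(A+e)F_e(A+e)\big].$$
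Inserting $\mathbf 1_\Omega(A)$ costs $\prec n\mathbb P(\Omega^c)\mathfrak b$. Discarding the irregular pairs and the denominators costs $\prec\mathfrak b$. By the same independence identity, removing $\mathbf 1_\Omega(A+e)$ costs $\prec\mathfrak b\,\mathbb E[\mathbf 1_{\Omega^c}\#\{\text{edges}\}]\prec n^{1/5}\mathfrak b$. ∎

After expanding $F_e(A+e)$ below, we restore the irregular pairs and the terms $a=b$ in the leading sums. This costs $\prec\mathfrak b$.

## Appendix C. Convergence of the resolvent

Let $\tilde V$ be a basis of the range of $V$ with $\tilde V^\top\Phi\tilde V=I$, whose first $m$ columns are $V_c\Gamma^{-1/2}$. For $z=-w/(\gamma n^{2/3})$, define
$$s_n(w)=-\gamma^{-1}n^{-2/3}\operatorname{Tr}X,\qquad \mathcal T_n(w)=-\gamma^{-1}n^{1/3}\tilde V^\top X\tilde V.$$
Both are $\prec1$ on $\Omega$. The function $s_n$ is a real constant plus $\sum_j(x_j-w)^{-1}$, where $x_j=-\gamma n^{2/3}\lambda_j(\mathcal H_0)$.

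We prove that $(s_n,\mathcal T_n)$ converges in law to $(s,\mathcal T)$, where $\mathcal T$ is defined by (1) in the dimension of $\tilde V$.

### C.1 The loop equations

Let $\psi$ be a bounded deterministic vector. Let $F$ be a polynomial, with coefficients $\prec1$, in variables $n^{-2/3}\operatorname{Tr}B_jX(z_j)$, where the $B_j$ are bounded and diagonal. Write $g_j=g(z_j)$. We claim that
$$\begin{aligned}
\mathbb E_\Omega\Big[&F\Big(\sum_a(S\psi-\psi)_aX_{aa}+z\sum_a\psi_a+\sum_{a,b}\psi_aS_{ab}(X_{aa}X_{bb}+g_{ab}^2)\Big)\\
&+2n^{-2/3}\sum_j\partial_jF\sum_{a,b}\psi_aS_{ab}\,g_{ab}(g_jB_jg_j)_{ab}\Big]\prec n^{1/5}.
\end{aligned}\tag{C1}$$

Start from the identity
$$X_{aa}=zg_{aa}-((uP-L)g)_{aa}-\sum_{e\in A}(W_eg)_{aa}.$$
Multiply by $\psi_aF$, sum over $a$, and apply Lemma 4 with $\mathfrak b=1$. By Lemma 1, $-W_eg(A+e)=T_eg(A)$. For regular $e$,
$$(T_eg)_{aa}=uX_{ab}+u^2(X_{bb}+X_{aa}X_{bb}+X_{ab}^2)+2u^3X_{ab}X_{bb}+O(\epsilon_e^3),$$
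$$\nabla_eF=2un^{-2/3}\sum_j\partial_jF\,(g_jB_jg_j)_{ab}+O_\prec(n^{-1/3}\epsilon_e).$$
The terms of third order contribute $\prec n^{-1}\sum_e\epsilon_e^3\prec n^{1/6}$.

Four terms remain that are absent from (C1). We bound them by (B1), using the flat vectors $\sqrt nPe_b$, $\sqrt nLe_b$ and $\sqrt n\operatorname{diag}(\psi)Pe_b$.

- The sums $\sum_a\psi_a((uP-L)g)_{aa}$ and $\sum_{a,b}\psi_aP_{ab}X_{ab}$ are $\prec n^{1/6}$.
- The sums $\sum_{a,b}\psi_aP_{ab}X_{ab}X_{bb}$ and $n^{-2/3}\sum_{a,b}\psi_aP_{ab}X_{bb}(g_jB_jg_j)_{ab}$ are $\prec1$. Here we also use $\sum_b|X_{bb}|\prec n^{2/3}$.

This proves (C1).

All terms of (C1) other than $F\sum_a(S\psi-\psi)_aX_{aa}$ are $\prec n^{1/3}$. Given a bounded diagonal $B$, choose $\psi$ with $S\psi-\psi=B-\langle B\phi\rangle\mathbf 1$. Take $F=n^{-2/3}\operatorname{Tr}((B-\langle B\phi\rangle I)X(\bar z))$. Then
$$\mathbb E_\Omega\big|\operatorname{Tr}BX-\langle B\phi\rangle\operatorname{Tr}X\big|^2\prec n.\tag{C2}$$

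Next take $\psi=\phi$ and $B_j=I$ in (C1), so that the first sum vanishes. The matrices $B=n\operatorname{diag}(Se_a)$ satisfy $\langle B\phi\rangle=\phi_a$. Apply (C2) and Lemma 3 first to these matrices and then to $\Phi^2$. Up to errors $\prec n^{1/3-1/400}$ in $L^1(\Omega)$,
$$\sum_{a,b}\phi_aS_{ab}X_{aa}X_{bb}=\frac{\langle\phi^3\rangle}n(\operatorname{Tr}X)^2,\qquad \sum_{a,b}\phi_aS_{ab}g_{ab}g'_{ab}=\frac{\langle\phi^3\rangle}n\operatorname{Tr}gg',$$
with $g'$ as in Lemma 3.

Recall that $\langle\phi^3\rangle=\gamma^{-3}$, and divide (C1) by $\gamma^{-1}n^{1/3}$. For every polynomial $F$ in $s_n(w_1),\dots,s_n(w_p)$, we obtain
$$\mathbb E_\Omega\Big[(s_n'(w)+s_n(w)^2-w)F+2\sum_j\partial_jF\;\partial_{w_j}\frac{s_n(w)-s_n(w_j)}{w-w_j}\Big]\prec n^{-1/400}.\tag{C3}$$

We now use the edge criterion of Bourgade and Huang (2026, Section 1.1) with $\beta=1$. It concerns random Nevanlinna functions generated by point configurations, having all moments on events of probability tending to one. It states that if the expectation in (C3) tends to zero for every monomial $F$, locally uniformly off the real axis, then the configurations converge vaguely in law to the Airy$_1$ process. Hence $\{x_j\}$ converges vaguely to $\{\mathfrak a_k\}$.

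### C.2 Moments and the largest point

As in Bourgade, Mody and Pain (2022), the loop equations also give moment bounds. Let $\eta=\operatorname{Im}w>0$, $\mathsf y=\operatorname{Im}s_n(w)$ and $\mathsf P=s_n(w)^2-w$. Taking $F=\mathsf P^{p-1}\bar{\mathsf P}^p$ in (C3) gives
$$\mathbb E_\Omega|\mathsf P|^{2p}\le\mathbb E_\Omega\Big[\frac{\mathsf y}\eta|\mathsf P|^{2p-1}+\frac{8p\,\mathsf y|s_n|}{\eta^2}|\mathsf P|^{2p-2}\Big]+o(1).\tag{C4}$$
Since $\mathsf y\le|s_n|\le|\mathsf P|^{1/2}+|w|^{1/2}$, it follows that
$$\limsup_n\|\mathsf P\mathbf 1_\Omega\|_{L^{2p}}\le C\big(1+p\eta^{-2}+\sqrt{p|w|}/\eta\big).\tag{C5}$$

Thus $s_n$ is tight as a holomorphic function. Every limit has the Airy representing measure. By (C5), every limit also satisfies $s(i\eta)-\sqrt{i\eta}\to0$ in probability. This determines the affine term in its Nevanlinna representation. So $s_n\to s$ in law, with convergence of all joint moments.

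We must also exclude points escaping to $+\infty$. On $\Omega$ we have $x_1\le\gamma n^{2/3}\zeta\prec1$. Take $w=x+i$ with $1\le x\le\gamma n^{2/3}\zeta$.

The larger of $|s_n\pm\sqrt w|$ is at least $\max(|s_n|,\sqrt x)$, and $\operatorname{Im}\sqrt w\le x^{-1/2}$. Therefore
$$\mathsf y\le(|\mathsf P|+1)/\sqrt x,\qquad \mathsf y|s_n|\le C(|\mathsf P|+1).$$
For $x$ above a large constant, (C4) with $p=2$ now gives $\mathbb E_\Omega|\mathsf P|^4\le C$.

A point in $[x,x+1]$ forces $\mathsf y\ge1/2$, and hence $|\mathsf P|\ge\sqrt x/2-1$. On $\Omega$ this has probability $O(x^{-2})$. Summing over integer $x$ shows that $x_1$ is tight from above. Consequently,
$$(x_1,\dots,x_k)\xrightarrow{d}(\mathfrak a_1,\dots,\mathfrak a_k).\tag{C6}$$

### C.3 The planted directions

Let $v=\tilde v_k$ and $v'=\tilde v_l$ be columns of $\tilde V$. Let $F$ be a monomial in values of $s_n$ and entries of $\mathcal T_n$. Since $Lv=0$,
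$$v^\top Xv'=zv^\top gv'-uv^\top Pgv'-\sum_{e\in A}v^\top W_egv'.$$
Multiply by $F$ and apply Lemma 4 with $\mathfrak b=n^{-5/6}$. For regular $e$,
$$v^\top T_egv'=\sum\nolimits^{\leftrightarrow}v_a\big(u(gv')_b+u^2X_{bb}(gv')_a+u^2X_{ab}(gv')_b\big)+O_\prec(n^{-5/6}\epsilon_e^2),$$
$$\nabla_e(\mathcal T_n)_{k'l'}(w_j)=-\gamma^{-1}n^{1/3}u\sum\nolimits^{\leftrightarrow}(g_j\tilde v_{k'})_a(g_j\tilde v_{l'})_b+O_\prec(n^{-1/3}\epsilon_e).$$
The jumps of $F$ are $\prec n^{-1/3}$, so all terms of second order total $\prec n^{-1/2}$. The term of order zero cancels $uv^\top Pgv'$.

For the remaining terms, introduce the flat vectors $h_b=n\operatorname{diag}(v)Se_b$. By (B1),
$$h_b^\top g\tilde v_{k'}=h_b^\top\tilde v_{k'}+O_\prec(n^{-1/3}).$$
The bounded deterministic vector $(h_b^\top\tilde v_{k'})_b$ has $\phi$-weighted average $v^\top\Phi\tilde v_{k'}=\mathbf 1_{k=k'}$. We evaluate the four terms of first order in $L^1(\Omega)$.

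- The term with $X_{bb}$ is $n^{-1}\sum_bX_{bb}h_b^\top gv'$. By (C2), it equals $\mathbf 1_{k=l}\,n^{-1}\operatorname{Tr}X+O_\prec(n^{-1/2})$.
- The term with $X_{ab}$ is $n^{-1}\sum_b(gh_b)_b(gv')_b\prec n^{-2/3}$.
- A jump of $s_n(w_j)$ contributes a multiple of $n^{-5/3}\sum_b(g_j^2h_b)_b(gv')_b\prec n^{-2/3}$.
- A jump of $(\mathcal T_n)_{k'l'}(w_j)$ contributes
$$-\gamma^{-1}n^{-2/3}\sum_b(h_b^\top g_j\tilde v_{k'})(gv')_b(g_j\tilde v_{l'})_b,$$
together with the term obtained by exchanging $k'$ and $l'$. By Lemma 3, the displayed expression equals $-\gamma^{-1}n^{-2/3}\mathbf 1_{k=k'}v'^\top gg_j\tilde v_{l'}+O_\prec(n^{-1/3-1/400})$.

Write $\mathcal T_n[w,w_j]=(\mathcal T_n(w)-\mathcal T_n(w_j))/(w-w_j)$. The resolvent identity gives $\tilde V^\top gg_j\tilde V=\gamma^2n^{1/3}\mathcal T_n[w,w_j]$. Dividing by $-\gamma n^{-1/3}$, we obtain
$$\begin{aligned}
&\mathbb E_\Omega\big[((\mathcal T_n)_{kl}(w)-\mathbf 1_{k=l}s_n(w))F\big]\\
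&\quad=\mathbb E_\Omega\sum_{j,k',l'}\frac{\partial F}{\partial(\mathcal T_n)_{k'l'}(w_j)}\big(\mathbf 1_{k=k'}\mathcal T_n[w,w_j]_{ll'}+\mathbf 1_{k=l'}\mathcal T_n[w,w_j]_{lk'}\big)+o(1).
\end{aligned}\tag{C7}$$

By Gaussian integration by parts in (1), the pair $(s,\mathcal T)$ satisfies (C7) exactly. Divided differences are Cauchy integrals over contours off the real axis. Thus (C7) expresses each joint moment through moments of lower degree in $\mathcal T_n$. By induction on this degree, all joint moments of $(s_n,\mathcal T_n)$ on $\Omega$ converge locally uniformly to those of $(s,\mathcal T)$.

By (C5) and Bernstein's inequality, the values of $s$ and $\mathcal T$ have $L^p$ norms $O(p)$. Their moments therefore determine their joint law. Locally bounded second moments give tightness. Hence $(s_n,\mathcal T_n)\to(s,\mathcal T)$ in law, locally uniformly on $\mathbb C\setminus\mathbb R$ and jointly with (C6).

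## Appendix D. Proof of Theorem 1 and Corollary 1: Limit law across the threshold

By Skorokhod's theorem, we may assume that the convergence in Appendix C is almost sure. Convergent Nevanlinna functions also converge across a real interval free of poles. So $\mathcal T_n\to\mathcal T$ locally uniformly near every real point that is not an Airy point.

**Part (a).** Fix a real $w$, and put $z=-w/(\gamma n^{2/3})$. Compute the inertia of
$$\begin{pmatrix}\mathcal H_0-z&V\\V^\top&\Lambda^{-1}\end{pmatrix}$$
using each of its two Schur complements. Since $\Lambda$ is positive definite,
$$n_-(\mathcal H-z)=n_-(\mathcal H_0-z)+n_-(\Lambda^{-1}-V^\top g(z)V).\tag{D1}$$

Multiply the last matrix by $n^{1/3}$. Then $r$ of its diagonal entries tend to $-\infty$, and the other noncritical diagonal entries tend to $+\infty$. All remaining entries are bounded. With $\mathcal T_n^c$ the leading $m\times m$ block of $\mathcal T_n$, the critical block equals
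$$\gamma\Gamma^{1/2}\mathcal T_n^c(w)\Gamma^{1/2}-\operatorname{diag}(\Lambda^\circ_{r+1},\dots,\Lambda^\circ_{r+m})+o(1).$$

The law of $\mathcal T$ is invariant under orthogonal conjugation, jointly with the Airy points. Also, $\det(\mathcal T(w)-\operatorname{diag}\omega)\ne0$ almost surely, because it is a nonzero polynomial in $\xi_1,\dots,\xi_m$ once the other variables are fixed. Therefore (D1) converges in law to $r$ plus the right side of (2), jointly for finitely many $w$.

The right side of (2) tends to zero as $w\to\infty$. Indeed, for $w_0>\mathfrak a_1$, the matrix $\mathcal T(w)-\mathcal T(w_0)$ increases to $\sum_k\xi_k\xi_k^\top/(w_0-\mathfrak a_k)$. This sum diverges in every direction, since $|\mathfrak a_k|\asymp k^{2/3}$. Convergence of the counting functions now proves (a).

**Part (b).** Put $\hat u=\hat\rho^{-1/2}$, and let $\hat{\mathcal H}$ be the estimated matrix. With $\hat P_0$ equal to $0$ or $\hat dJ$,
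$$\hat{\mathcal H}=\mathcal H_0(\hat u)-(\hat u/u_*)V\Lambda V^\top+\hat u(\hat P_0-P_0).$$
Take $\eta=n^{-c/2}$. By Taylor's formula and Lemma 2, with probability tending to one,
$$\pm(\hat{\mathcal H}-\mathcal H)\preceq\eta(\mathcal Q+\zeta I+C\theta VV^\top).$$
Thus $\hat{\mathcal H}$ lies between the two matrices
$$(1\pm\eta)(\mathcal H_0-V\Lambda_\pm V^\top)\pm4\eta\zeta I,\qquad \Lambda_\pm=I+\frac{\Lambda-I+O(\eta\theta)}{1\pm\eta},\tag{D2}$$
where $\Lambda_\pm$ are deterministic and diagonal.

We have $\eta\theta=o(n^{-1/3})$ and $\eta\zeta=o(n^{-2/3})$. The proof of (a) therefore gives the same limit law for both matrices in (D2). Monotonicity of eigenvalues proves (b).

**Part (c).** The roots $\mathfrak a_j^\omega$ strictly interlace the poles of $\mathcal T$. Hence $\mathcal T_n$ and $\mathcal T_n'$ converge near each root.

Let $z=\lambda_{r+j}(\mathcal H)$ and $x=\Lambda V^\top\psi_j$. Then
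$$\psi_j=g(z)Vx,\qquad (\Lambda^{-1}-V^\top g(z)V)x=0.$$
By the description of this matrix in part (a), the noncritical coordinates of $x$ are $o(|x|)$. Its critical coordinate is $(1+o(1))v^\top\psi_j$. Therefore
$$1=x^\top V^\top g(z)^2Vx=(1+o(1))\,\gamma^2\Gamma n^{1/3}\,\mathcal T'(\mathfrak a_j^\omega)(v^\top\psi_j)^2,$$
which proves (c). ∎

**Corollary 1.** If $\operatorname{rank}P\le K_0$, then $V$ has at most $K_0$ columns. Interlacing and (D2) give
$$\lambda_{K_0+1}(\hat{\mathcal H})\ge(1-\eta)\lambda_1(\mathcal H_0)-o(n^{-2/3}).$$
The level bound follows from (C6).

The limiting rejection probabilities follow from Theorem 1(b). The limit laws have no atom at $q_\alpha$, because a fixed real number is almost surely neither a pole nor a root. ∎

## Appendix E. Proof of Proposition 2: Estimated parameters

Let $\nu$ be the spectral measure of $P$ at $\mathbf 1/\sqrt n$. Then $\nu(\{\rho\})=\langle\phi^2\rangle^{-1}\ge c$. Removing walks with a repeated node gives
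$$\mathbb E\mathsf p_l=\int x^l\,d\nu+O(C^l/n).$$

To bound the variance, fix one path. Consider second paths that share edges with it in $j\ge1$ maximal runs. There are at most $2^l$ patterns of shared edges and at most $(2l+2)^j$ placements of the runs. The free nodes and new edges contribute at most $C^ln^{1-j}$. Summing over $j$ gives $\operatorname{Var}\mathsf p_l\le C^l/n$ for $l=O(\log n)$.

Since $k=o(\log n)$, with probability tending to one we have
$$\max_{l\le2k+1}\Big|\mathsf p_l-\int x^l\,d\nu\Big|\le n^{-1/2+o(1)}.$$
This proves the claim for $\hat d$.

Let $Q$ be a polynomial of degree at most $k$, and let $|Q|$ be the norm of its coefficient vector. The ratio defining $\hat\rho$ equals
$$\frac{\int xQ^2\,d\nu+O(n^{-1/2+o(1)})|Q|^2}{\int Q^2\,d\nu+(1+o(1))n^{-2/5}|Q|^2},$$
which is at most $\rho$.

For a lower bound, choose
$$Q(x)=(x/\rho)^{k/2}\prod_\mu\frac{x-\mu}{\rho-\mu},$$
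where the product runs over the $k/2$ eigenvalues other than $\rho$ that are largest in modulus. The remaining eigenvalues are $O(k^{-1/2})$, because $\|P\|_F=O(1)$. On them, $Q$ is at most $C^kk^{-k/4}$ in absolute value, which is smaller than any power of $1/n$. Moreover $Q(\rho)=1$ and $|Q|\le C^k=n^{o(1)}$. Hence $\hat\rho\ge\rho-n^{-2/5+o(1)}$.

Finally, let $l=\lceil\log\log n\rceil$. Then
$$\mathbb E\mathsf s_l=\langle(P^l\mathbf 1)^3\rangle+O(C^l/n).$$
Two copies of the three-legged tree that share an edge have a connected union, and there are at most $(Cl)^{Cl}$ overlap patterns. So $\operatorname{Var}\mathsf s_l\le(Cl)^{Cl}/n=o(1)$.

The spectral gap gives $\rho^{-l}P^l\mathbf 1=\phi/\langle\phi^2\rangle+o(1)$, uniformly over the coordinates. Therefore $\hat\gamma-\gamma\to0$ in probability. ∎
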